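\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SB}{S^{\mathrm{Betti}}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\End}{\operatorname{End}}
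\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Non-abelian normal functions and Betti strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gao and Zhang deduced from the mixed Ax--Schanuel theorem that the Betti strata of an admissible normal function are Zariski closed. We prove the Zariski closedness for normal functions with values in moduli spaces of stable vector bundles, in every rank and over any family of curves of genus $g\ge 2$. Here the Betti foliation is the non-linear foliation by isomonodromic deformations, to which the known Ax--Schanuel theorems do not apply. We replace them by a maximum principle.

We then reverse the usual order of the argument. For isomonodromic germs with at least $2g+O(1)$ moduli, we compute the Betti rank and deduce an Ax--Schanuel theorem. The rank formula fails for $2g-1$ moduli. We also prove a height inequality over function fields which strengthens Bogomolov's inequality.
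\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: Betti maps and positivity of heights}
A section of an abelian scheme has real coordinates with respect to the period lattice. The resulting Betti map \cite{ACZ,Ga} controls the growth of the N\'eron--Tate height in the family \cite{DGH}. Gao and Zhang \cite{GZ1} carried this picture over to the Beilinson--Bloch heights of the Ceresa and Gross--Schoen cycles. In \cite{GZ2} they established its geometric half for every admissible normal function of weight $-1$: the Betti strata are Zariski closed, and the Betti rank is given by a group-theoretic formula.

Vector bundles on curves also have a height. It is the second Chern character of a model, and it is non-negative by Bogomolov's inequality and its arithmetic analogue \cite{Mo}. In rank one it is the N\'eron--Tate height. S.-W.~Zhang \cite{Zh} has recently proposed a theory of such canonical heights in families. The Betti map of that theory is the Narasimhan--Seshadri correspondence.

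The proofs in \cite{Ga,GZ2} rest on Ax--Schanuel theorems \cite{Ch,GK}, and hence on a finite-dimensional algebraic group acting transversally to the Betti foliation. Such a group is also needed in the differential approach of \cite{BCFN}. In rank at least two there is none, because the monodromy acts on a character variety through the mapping class group. \emph{In this paper we develop the geometric theory of Betti strata in this non-linear setting.}

\subsection{Setup and main results}\label{SubsectionSetup}
Let $S$ be a quasi-projective variety over $\BC$, and let $f\colon X\to S$ be a smooth projective family of connected curves of genus $g\ge 2$. A \emph{non-abelian normal function} on $S$ is a tuple
\[
\nu=(\sV_1,\dots,\sV_k)
\]
of algebraic vector bundles on $X$ whose restrictions to every fiber $X_s$ are stable of degree $0$. Write $n_i=\rk\sV_i$ and $\sV=\bigoplus_i\sV_i$.

By \cite{NS}, the bundle $\sV_{i,s}$ comes from an irreducible representation $\rho_{i,s}\colon\pi_1(X_s)\to \mathrm U(n_i)$, which is unique up to conjugation. Over a small open subset $S^\circ$ of $S(\BC)$, we identify all the groups $\pi_1(X_s)$ with one group $\pi$. This gives the \emph{Betti map}
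\[
b\colon S^\circ\longrightarrow R:=\prod_i\Hom^{\mathrm{irr}}(\pi,\mathrm U(n_i))/\mathrm U(n_i),\qquad s\longmapsto\rho_s=(\rho_{i,s})_i .
\]
Its target is a real manifold, but its fibers are complex analytic (Lemma~\ref{LemmaClosed}). We call them the \emph{Betti fibers}. They are the loci along which the bundles deform isomonodromically.

\subsubsection{Betti strata}
For an integer $t\ge0$, put
\[
\SB(t):=\{s\in S(\BC):\ \dim_s b^{-1}(b(s))\ge t\}.
\]
Our main result holds with no condition on the genus, the ranks or the monodromy.

\begin{thm}\label{ThmClosed}
The set $\SB(t)$ is Zariski closed in $S$ for every $t\ge0$.
\end{thm}

If every $n_i$ equals $1$, then $\nu$ is a section of a power of the relative Jacobian. In that case Theorem~\ref{ThmClosed} is contained in \cite[Thm.~1.1]{GZ2}, and we obtain a proof without functional transcendence.

\subsubsection{Betti rank}
Let $S$ be smooth and irreducible. The kernel of $\mathrm db_s$ is a complex subspace of $T_sS$, and the \emph{Betti rank} is
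\[
r(\nu):=\max_{s}\ \operatorname{codim}_{\BC}\ker \mathrm db_s .
\]
Let $\KS_s\colon T_sS\to H^1(X_s,T_{X_s})$ be the Kodaira--Spencer map. In the next two theorems we assume that $n_i\ge2$ and that each $\det\sV_{i,s}$ is trivial. We set
\[
\fg:=\bigoplus_i\mathfrak{su}(n_i),\qquad N:=\dim\fg ,
\]
and let $\pi_1(X_s)$ act on $\fg$ by $\mathrm{Ad}\,\rho_s$. The moduli space of such tuples on a fixed curve has dimension $N(g-1)$.

\begin{thm}\label{ThmRank}
Let $s$ be a point at which $\mathrm db$ has maximal rank, and assume that
\begin{equation}\label{EqModuli}
\dim\KS_s(\ker \mathrm db_s)\ge 2g+3N^2 .
\end{equation}
Then the image of $\mathrm db_s$ equals $H^1(X_s,\fa)$ for a subrepresentation $\fa\subseteq\fg$. In particular
\[
r(\nu)=(g-1)\dim\fa .
\]
\end{thm}

The left side of \eqref{EqModuli} is the number of moduli of the curves in the Betti fiber, out of a possible $3g-3$. The term $2g$ is optimal: the conclusion fails for a family whose Betti fibers have $2g-1$ moduli (Remark~\ref{RmkSharp}).

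\subsubsection{Ax--Schanuel}
In the abelian theory, the two statements above are consequences of Ax--Schanuel. Here they imply it.

\begin{thm}\label{ThmAS}
Let $S$ be smooth and irreducible. Let $Z$ be a connected complex submanifold of an open subset of $S$ which lies in a Betti fiber $b^{-1}(\rho)$ and is Zariski dense in $S$. Assume:
\begin{enumerate}
\item[(i)] the representations $\mathfrak{sl}_{n_i}(\BC)$ of $\pi$ given by $\mathrm{Ad}\,\rho_i$ are irreducible and pairwise non-isomorphic;
\item[(ii)] the map from $Z$ to Teichm\"uller space has rank at least $2g+3N^2$ somewhere.
\end{enumerate}
Then either some $\sV_i$ is isomonodromic over the whole of $S$, or
\[
\dim S\ \ge\ \dim Z+N(g-1).
\]
\end{thm}

Condition (i) holds if $\rho$ has dense image in $\prod_i\mathrm{SU}(n_i)$. To read the theorem as a transcendence statement, fix such a $\rho$ and an arbitrary analytic germ $Z$ in Teichm\"uller space of dimension at least $2g+3N^2$. The moduli of the curve and of the $k$ bundles defined by $\rho$ are holomorphic functions on $Z$. Take for $S$ a cover of the Zariski closure of their image. The theorem says that these functions have transcendence degree at least $\dim Z+N(g-1)$, unless one of the $k$ isomonodromic deformations is part of an algebraic one.

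\subsubsection{A height inequality}
The first Betti stratum governs the positivity of the height over function fields. Let $S$ and $\nu$ be arbitrary again, and let $H$ be an ample line bundle on a projective compactification of $S$.

\begin{thm}\label{ThmHeight}
There exists $\epsilon>0$ with the following property. Let $T$ be a smooth connected projective curve, $T^\circ\subseteq T$ a dense open subset, and $\phi\colon T^\circ\to S$ a morphism with image not contained in $\SB(1)$. Let $\sW$ be a vector bundle which extends $\phi^*\sV$ to a smooth projective model over $T$ of $X\times_ST^\circ$. Then
\[
c_2(\sW)-\tfrac12c_1(\sW)^2\ \ge\ \epsilon\deg_T\phi^*H .
\]
\end{thm}

All of our results are geometric. They do not address the sign of Beilinson--Bloch heights over number fields, and Theorems~\ref{ThmRank} and~\ref{ThmAS} say nothing about Betti fibers with few moduli.

\subsection{Method and earlier work}
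The Betti fibers are the null loci of a closed semipositive $(1,1)$-form $\omega$. For a constant family of curves, this is the Weil--Petersson form on the moduli of bundles \cite{ST}. Suppose that $\omega$ is positive somewhere on a subvariety $Y$. We construct a function on $Y$ which tends to $-\infty$ at the boundary and which, outside an algebraic hypersurface, is strictly subharmonic on every disc in a Betti fiber. The maximum principle then confines every closed union of such discs to the hypersurface. The construction needs polynomial bounds for the Narasimhan--Seshadri metric under arbitrary degenerations of the curve and the bundle. We obtain them from a semi-algebraic property of this metric.

Sections of semipositive line bundles on open varieties are produced by $L^2$ methods in \cite{BBHJ,Dong}, in the study of volumes and nefness. The last part of the proof of Theorem~\ref{ThmRank} adapts an argument of Landesman and Litt \cite{LL}. They combine Clifford's theorem with the obstruction, studied in \cite{BHH}, to deforming a subbundle isomonodromically. Pila and Tsimerman \cite{PT} prove an Ax--Schanuel theorem for the Riemann--Hilbert correspondence in rank one on a fixed variety.

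\subsection{Organization of the paper}
In \S\ref{SectionBetti} we collect the local properties of the Betti map and the Betti form. In \S\ref{SectionModerate} we prove the maximum principle for a class of forms which we call moderate, and in \S\ref{SectionGrowth} we show that the Betti form belongs to this class. Theorems~\ref{ThmClosed} and~\ref{ThmHeight} are proved in \S\ref{SectionClosed}, and Theorems~\ref{ThmRank} and~\ref{ThmAS} in \S\ref{SectionRank}. We end with some questions in \S\ref{SectionFuture}.

Throughout, $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Topological terms refer to the Euclidean topology unless the Zariski topology is mentioned.

\section{The Betti map and the Betti form}\label{SectionBetti}

\subsection{The derivative of the Betti map}
In this subsection and the next, $S$ is a complex manifold. Each $\sV_{i,s}$ has a flat Hermitian metric, unique up to a scalar. By the implicit function theorem, these metrics can be chosen to form a smooth metric $h$ on $\sV$; see \cite{ST}. Let $F$ be the curvature of its Chern connection on $X$. It vanishes on the fibers of $f$.

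For $v\in T_sS$, choose a smooth lift $\tilde v$ of type $(1,0)$ along $X_s$, and put
\[
\alpha_v:=(\iota_{\tilde v}F)|_{X_s}\in A^{0,1}\Big(X_s,\bigoplus\nolimits_i\End\sV_{i,s}\Big).
\]
This form is complex linear in $v$. It depends neither on the lift nor on the scaling of $h$. The \emph{Betti form} is the closed $(1,1)$-form
\[
\omega:=-f_*\ch_2(\sV,h)=\frac1{8\pi^2}f_*\operatorname{tr}(F\wedge F).
\]
It commutes with base change, and it is the sum of the Betti forms of the $\sV_i$.

\begin{lemma}\label{LemmaForm}
The form $\alpha_v$ is harmonic, and
\[
\mathrm db_s(v+\bar v)=[\alpha_v-\alpha_v^*],\qquad \omega(v,\bar v)=\frac{i}{4\pi^2}\|\alpha_v\|^2_{L^2}.
\]
Hence $\omega$ is semipositive, and its kernel at $s$ is $\ker \mathrm db_s$.
\end{lemma}

\begin{proof}
Identify the nearby fibers of $(X,\sV)$ by the flow of a lift of $v+\bar v$ and by parallel transport. Then the derivative of the flat connection on the fiber is $\iota_{\tilde v+\bar{\tilde v}}F|_{X_s}=\alpha_v-\alpha_v^*$. This form is closed, and it represents $\mathrm db_s(v+\bar v)$ in $T_{\rho_s}R=H^1(X_s,\bigoplus_i\mathfrak u(n_i))$. Applying this to $v$ and to $iv$, we see that $\alpha_v$ is closed. A closed $(0,1)$-form on a curve is harmonic.

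Take a coordinate $t$ on a disc in $S$ and a coordinate $\zeta$ on the fibers. Since $F_{\zeta\bar\zeta}=0$ and $F_{\zeta\bar t}=F_{t\bar\zeta}^*$, we have
\[
\operatorname{tr}(F\wedge F)=2|F_{t\bar\zeta}|^2\,(i\,dt\wedge d\bar t)\wedge(i\,d\zeta\wedge d\bar\zeta).
\]
This gives the formula for $\omega$.
\end{proof}

\subsection{Donaldson's functional}
Let $h_1$ be any smooth metric on $\sV$. Integrating the Bott--Chern form of $h_1$ and $h$ over the fibers gives
\begin{equation}\label{EqDonaldson}
\omega=-f_*\ch_2(\sV,h_1)+dd^cM,\qquad\text{with } M \text{ smooth and } M\le0 .
\end{equation}
Indeed, up to a positive factor, $M(s)$ is the value at $h$ of Donaldson's functional on $X_s$ based at $h_1$. This functional vanishes at $h_1$, is convex along geodesics in the space of metrics, and has the flat metrics as critical points; see \cite[\S1.2]{Do} and \cite[VI.3]{Ko}. So $M(s)\le 0$.

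\subsection{Semi-continuity}
Now let $S$ be any reduced complex space. Near a given point, the family is induced by a holomorphic map $S\to P$, where $P$ is the base of the Kuranishi family of the curve together with the $k$ bundles. The space $P$ is smooth. The map $q$ from $P$ to Teichm\"uller space is a submersion, with relative tangent space $\bigoplus_iH^1(X_s,\End\sV_{i,s})$. By Lemma~\ref{LemmaForm} and Hodge theory,
\begin{equation}\label{EqDiffeo}
(q,b)\ \text{is a local diffeomorphism on }P .
\end{equation}

\begin{lemma}\label{LemmaClosed}
The Betti fibers are complex analytic, and $\SB(t)$ is closed in $S(\BC)$.
\end{lemma}

\begin{proof}
On $P$, the fibers of $b$ are submanifolds with complex tangent spaces, and they are transverse to the fibers of $q$. So in holomorphic coordinates $(q,w)$ they are graphs $w=\sigma(\rho,q)$, where $\sigma$ is smooth and is holomorphic in $q$. The Betti fiber $F_s$ through $s\in S$ is therefore cut out by the holomorphic equations $w=\sigma(b(s),q)$, which depend continuously on $s$.

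Suppose that $\dim_sF_s<t$, and embed a neighborhood of $s$ in some $\BC^m$. Choose a linear map $\ell\colon\BC^m\to\BC^{t-1}$ such that $s$ is isolated in $F_s\cap\ell^{-1}(\ell(s))$. Choose a small ball $B$ about $s$ whose boundary misses this set. For $s'$ near $s$, the set $F_{s'}\cap\ell^{-1}(\ell(s'))$ also misses $\partial B$. Its intersection with $B$ is compact and analytic, hence finite. Thus $\dim_{s'}F_{s'}<t$.
\end{proof}

\section{Moderate forms and a maximum principle}\label{SectionModerate}

Let $U$ be a smooth irreducible affine variety of dimension $d\ge1$, embedded as a closed subvariety of $\BC^m$ with coordinates $y_1,\dots,y_m$. Put
\[
\tau:=\log(2+|y|^2),\qquad\omega_0:=dd^c\tau .
\]
From now on, $C$ denotes a constant which is independent of the point of $U$ and may change from line to line. We use the following fact \cite[\S2.6]{BCR}.

\medskip
\noindent\textbf{(SA)} \emph{A semi-algebraic function on a closed semi-algebraic subset of a Euclidean space which is bounded on bounded sets has at most polynomial growth.}
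\medskip

Thus every locally bounded semi-algebraic function on $U$ is at most $e^{C\tau}$.

\begin{defn}
A smooth semipositive $(1,1)$-form $\omega$ on $U$ is \emph{moderate} if
\begin{enumerate}
\item[(M1)] $\omega=dd^c\Phi$ for a smooth function $\Phi\le C\tau$;
\item[(M2)] $\omega\le e^{C\tau}\omega_0$.
\end{enumerate}
\end{defn}

This notion does not depend on the embedding. It is preserved by sums and by restriction to affine Zariski open subsets. \emph{Shrinking} $U$ will mean passing to such a subset, with its own function $\tau$.

\begin{prop}\label{PropSection}
Let $\omega=dd^c\Phi$ be moderate, with $\omega^d\not\equiv0$. After shrinking $U$, there are a regular function $p\ne0$ on $U$ and an integer $l\ge1$ such that
\[
\log|p|^2\le l\Phi-\tau .
\]
\end{prop}

\begin{proof}
Shrink $U$ so that it admits an \'etale map $z\colon U\to\BC^d$. Let $\lambda$ be the pull-back of Lebesgue measure.

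\emph{Step 1: the oscillation of $\Phi$.} The derivatives $\partial y_j/\partial z_i$ are regular functions, so they are bounded by $e^{C\tau}$. Hence for each $y\in U$, the branch of $z^{-1}$ through $y$ continues to the ball of radius $e^{-C\tau(y)}$ about $z(y)$, and stays within distance $1$ of $y$. Denote its image by $B(y)$.

For large $C$, the function $\Phi-C\tau$ is non-positive and $C\omega_0$-plurisubharmonic. So it extends to a quasi-plurisubharmonic function on a resolution of the closure of $U$ in $\BP^m$. In particular $\Phi\in L^1(\omega_0^d)$, and therefore $\int_{B(y)}|\Phi|\,d\lambda\le e^{C\tau(y)}$. By (M2), the Laplacian of $\Phi$ in the coordinates $z$ is bounded by $e^{C\tau(y)}$ on $B(y)$. The interior gradient estimate for the Poisson equation now gives $|d\Phi|\le e^{C\tau}$. After increasing the constant in the radius of $B(y)$, we obtain
\begin{equation}\label{EqOsc}
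|\Phi-\Phi(y)|\le1\quad\text{on }B(y).
\end{equation}

Let $\mathcal H_l$ be the space of holomorphic functions $p$ on $U$ with $\int|p|^2e^{-l\Phi-\tau}d\lambda<\infty$. By \eqref{EqOsc} and the mean value inequality on $B(y)$, each $p\in\mathcal H_l$ satisfies
\begin{equation}\label{EqPointwise}
\log|p|^2\le l\Phi+C_0\tau+O_{p,l}(1),
\end{equation}
where $C_0$ is \emph{independent of $l$}.

\emph{Step 2: $\mathcal H_l$ is large.} Choose $y_0$ at which $\omega>0$. Choose a cutoff function $\chi$ which equals $1$ near $y_0$ and is supported in a coordinate ball on which $\omega>0$. For small $c>0$, the function
\[
\Psi=\Phi+c\chi\log|z-z(y_0)|^2
\]
is plurisubharmonic. Let $Q$ be a polynomial in $z$. Apply H\"ormander's theorem for $(d,1)$-forms on the Stein manifold $U$, with the metric $\omega_0$ and the weight $l\Psi+\tau$ \cite[VIII.6]{De}. It gives a solution of $\bar\partial u=\bar\partial(\chi Q)$ with $\int|u|^2e^{-l\Psi-\tau}d\lambda<\infty$. Then $\chi Q-u\in\mathcal H_l$, and $u$ vanishes at $y_0$ to order greater than $cl-d$. Hence $\dim\mathcal H_l\ge c_1l^d$ for large $l$, with $c_1>0$.

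\emph{Step 3: decay at infinity.} Let $\mathcal P_a$ be the space of holomorphic functions on $U$ which are $O(|y|^a)$ at infinity. They extend to sections of $\sO(a)$ on the normalization of the closure of $U$ in $\BP^m$. So they are regular, and $\dim\mathcal P_a\le C_2a^d$ for $a\ge 1$. By \eqref{EqPointwise} and (M1), we have $\mathcal H_l\subseteq\mathcal P_{C_1l}$ for some integer $C_1$.

Fix an integer $e\ge 1$ with $(e+1)c_1>C_2(C_1+1)^d$. Let $l$ be large and put $a=\lfloor l/e\rfloor$. For each coordinate $y_j$, the linear map
\[
\mathcal H_l^{\,e+1}\longrightarrow\mathcal P_{(C_1+1)l},\qquad(p_0,\dots,p_e)\longmapsto\sum_{\mu}p_\mu y_j^{a\mu}
\]
has a non-zero kernel, for reasons of dimension. Take a non-zero element of the kernel, and let $p^{(j)}$ be its last non-zero entry. Cauchy's bound for the roots of a polynomial gives
\[
|p^{(j)}|\cdot\max(1,|y_j|)^a\le2\max_\mu|p_\mu| .
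\]
By \eqref{EqPointwise}, the product $p=\prod_jp^{(j)}$ satisfies
\[
\log|p|^2\le ml\Phi+(mC_0-a)\tau+O(1).
\]
We take $l$ so large that $a\ge mC_0+1$, and multiply $p$ by a small constant.
\end{proof}

\begin{thm}\label{ThmMax}
Let $\omega$ be a moderate form on $U$, and let $K\subseteq U$ be a closed subset. Assume that every point of $K$ is the center of a non-constant holomorphic disc $\gamma\colon\mathbb D\to U$ with $\gamma(\mathbb D)\subseteq K$ and $\gamma^*\omega=0$. If $K$ is Zariski dense in $U$, then $\omega^d\equiv0$.
\end{thm}

\begin{proof}
Suppose that $\omega^d\not\equiv0$. The hypotheses survive shrinking $U$, so let $p$ and $l$ be as in Proposition~\ref{PropSection}. The function
\[
u=\log|p|^2-l\Phi+\tfrac12\tau
\]
is upper semi-continuous, and $u\le-\frac12\tau$ tends to $-\infty$ at infinity. Since $K$ is Zariski dense, $u$ is not identically $-\infty$ on $K$. So $u|_K$ attains a finite maximum at some point $y$.

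Let $\gamma$ be a disc centered at $y$ as in the statement. Near $0$ we have $dd^c(u\circ\gamma)=\frac12\gamma^*\omega_0\ge0$, and $u\circ\gamma$ has a maximum at $0$. So $u\circ\gamma$ is constant near $0$. Hence $\gamma^*\omega_0=0$ near $0$, and $\gamma$ is constant. This is a contradiction.
\end{proof}

\section{The growth of the Betti form}\label{SectionGrowth}

Let $U$ be as in \S\ref{SectionModerate}. Let $f\colon X\to U$ and $\nu$ be as in \S\ref{SubsectionSetup}.

\begin{thm}\label{ThmModerate}
After shrinking $U$, the Betti form of $\nu$ is moderate.
\end{thm}

We check (M1) in \S\ref{SubsectionM1}. The rest of the section proves (M2).

\subsection{The potential}\label{SubsectionM1}
Choose smooth projective compactifications $\bar f\colon\bar X\to\bar U$ such that $\sV$ extends to a vector bundle $\bar\sV$ on $\bar X$. Fix a smooth metric $h_1$ on $\bar\sV$ and a K\"ahler form $\Omega$ on $\bar X$. For large $a$, both
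\[
T_1=\bar f_*\big(a\Omega^2-\ch_2(\bar\sV,h_1)\big)\qquad\text{and}\qquad T_2=\bar f_*(a\Omega^2)
\]
are closed positive $(1,1)$-currents on $\bar U$, smooth on $U$. By \eqref{EqDonaldson},
\[
T_1+dd^cM=\omega+T_2\ge0\quad\text{on }U .
\]
Since $M\le0$, the sum of $M$ and a local potential of $T_1$ is locally bounded above near $\bar U\setminus U$, so it extends to a plurisubharmonic function. Thus $\omega+T_2$ extends to a closed positive current $T_3$ in the cohomology class of $T_1$.

In particular $\omega$ has finite mass. Its extension by zero, denoted $\bar\omega$, is closed by the Skoda--El Mir theorem. The current $T_3-T_2-\bar\omega$ is closed, of order $0$, and supported on $\bar U\setminus U$. By the support theorem it is a real divisor. (For these two theorems see \cite[III.2]{De}.) The class of $T_3-T_2$ is the algebraic class $-\bar f_*\ch_2(\bar\sV)$. Hence $\bar\omega$ is cohomologous to a real divisor $\sum_jc_jD_j$.

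By the $\partial\bar\partial$-lemma, $\omega=dd^c\Phi$ outside the $D_j$, where $\Phi+\sum_jc_j\log\|1_{D_j}\|^2$ is quasi-plurisubharmonic on $\bar U$ and hence bounded above. Shrink $U$ so that it misses the $D_j$. Then $\Phi\le C\tau$, which is (M1).

When $\bar U$ is a curve, $T_2$ has no atoms, and the same argument gives
\begin{equation}\label{EqMass}
\int_U\omega\ \le\ \int_{\bar U}(T_1-T_2)\ =\ c_2(\bar\sV)-\tfrac12c_1(\bar\sV)^2 .
\end{equation}

\subsection{Uniform generation of flat bundles}
Embed $X$ in $\BP^r\times U$. Let $\kappa$ be the Fubini--Study form and let $\operatorname{dist}$ be the chordal distance on the fibers. Give $L:=K_{X/U}\otimes\sO(2)$ the induced metric, which is semi-algebraic.

We will use the following \emph{standard discs}. Fix finitely many algebraic vector bundles on $X$, including $T_{X/U}$ and $L$, with smooth semi-algebraic metrics. Then each $x\in X_y$ is the center of a coordinate disc $\{|\zeta|<1\}\subseteq X_y$, with holomorphic frames of these bundles, such that:
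\begin{itemize}
\item the matrices of the metrics, their inverses and their first derivatives are bounded by $e^{C\tau(y)}$;
\item $\operatorname{dist}(x,\cdot)\ge e^{-C\tau(y)}|\zeta|$.
\end{itemize}
To see this, cover $X$ by finitely many affine open sets, each with algebraic frames and a relative \'etale coordinate. By (SA) and the properness of $f$, the point $x$ lies in one of them with affine coordinates bounded by $e^{C\tau(y)}$. Construct the disc as $B(y)$ was constructed in the proof of Proposition~\ref{PropSection}, rescale the coordinate, and apply (SA) again.

\begin{defn}
Let $A\ge1$. A Hermitian holomorphic bundle on a curve is \emph{$A$-generated} if every vector $v$ in every fiber is the value of a global section $\sigma$ with $\sup|\sigma|\le A|v|$.
\end{defn}

\begin{lemma}\label{LemmaGeneration}
For every $y\in U$ and every flat Hermitian bundle $\sW$ on $X_y$, the bundle $\sW\otimes L$ is $e^{C\tau(y)}$-generated. Its sections satisfy $\sup|\sigma|\le e^{C\tau(y)}\|\sigma\|_{L^2}$.
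\end{lemma}

\begin{proof}
The second assertion is the mean value inequality on standard discs, in a flat unitary frame of $\sW$.

For the first, let $v$ be a vector over $x$. Extend it to a section $\tilde v$ over the standard disc at $x$ which is constant in the given frames. Let $\chi(\zeta)$ be a fixed cutoff function. Since $dd^c\log\operatorname{dist}(x,\cdot)^2\ge-\kappa$, the bundle $\sW\otimes\sO(2)$ with the weight $\operatorname{dist}(x,\cdot)^{-2}$ has curvature at least $\kappa$. H\"ormander's theorem gives a solution of $\bar\partial u=\bar\partial(\chi\tilde v)$ with
\[
\int_{X_y}|u|^2\operatorname{dist}(x,\cdot)^{-2}\kappa\le e^{C\tau(y)}|v|^2 .
\]
Then $u(x)=0$. So $\sigma=\chi\tilde v-u$ is holomorphic, $\sigma(x)=v$, and $\|\sigma\|_{L^2}\le e^{C\tau(y)}|v|$.
\end{proof}

\subsection{A polynomial bound for the flat metric}
The Betti form is additive, so for (M2) we may assume that $\sV$ is a single fiberwise stable bundle, of rank $n$. Fix an integer $j>\deg L|_{X_y}$, and put
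\[
\sV^{[\mu]}:=(\wedge^\mu\sV)^{\otimes j}\otimes L\qquad(1\le\mu\le n).
\]
These bundles and $\sV\otimes L$ have no $H^1$ on the fibers. So their direct images are locally free and commute with base change. Shrink $U$ so that the direct images are free, and write $f_*(\sV\otimes L)=\sO_U^{\,D}$. By Lemma~\ref{LemmaGeneration}, the evaluation map $\ev_x\colon\BC^D\to(\sV\otimes L)_x$ is onto for each $x\in X$.

For a positive definite Hermitian matrix $Q$ of size $D$, let $h_Q$ be the metric on $\sV$ for which the unit ball of $(\sV\otimes L)_x$ is the image of the unit ball of $\BC^D$ under $\ev_x\circ Q$. Let $h_0$ be the metric obtained from the identity matrix. If the operator norm $\|Q\|$ equals $1$, then $h_Q\ge h_0$.

The flat metric is transcendental, but being $A$-generated is a semi-algebraic condition on $h_Q$. Consider the semi-algebraic set
\[
\mathcal S:=\big\{(y,A,Q):\ \|Q\|=1,\ \ (\sV^{[\mu]}_y,h_Q)\text{ is $A$-generated for }1\le\mu\le n\big\}.
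\]

\begin{lemma}\label{LemmaSemiAlg}
For all $(y,A,Q)\in\mathcal S$ we have $h_Q\le (Ae^{\tau(y)})^Ch_0$ on $X_y$.
\end{lemma}

\begin{proof}
Consider the supremum of $h_Q/h_0$ over all non-zero vectors of $\sV_y$ and all $Q$ with $(y,A,Q)\in\mathcal S$, taken to be $0$ if there is no such $Q$. It is a semi-algebraic function of $(y,A)$ and is non-decreasing in $A$. By (SA), it suffices to show that it is bounded when $A$ is fixed and $y$ ranges over a compact set.

So take a sequence $(y_i,A,Q_i)\in\mathcal S$ with $y_i\to y$ and $Q_i\to Q$. The limit $Q$ is semidefinite of norm $1$. Let $\sF\otimes L\subseteq\sV_y\otimes L$ be the subsheaf generated by the image of $Q$, and let $\mu\ge1$ be its rank. It is enough to prove that $\sF=\sV_y$. Indeed, $\ev_x\circ Q$ is then onto for all $x\in X_y$, so $h_{Q_i}/h_0$ stays bounded.

Let $\psi_i(x)$, for $x\in X_{y_i}$, be the operator norm of $\wedge^\mu(\ev_x\circ Q_i)$ with respect to $h_0$. It equals the norm of the identity map $(\wedge^\mu\sV_x,h_{Q_i})\to(\wedge^\mu\sV_x,h_0)$. Define $\psi$ on $X_y$ in the same way from $Q$. Locally on $X_y$, the function $\psi$ is comparable to the $h_0$-norm of a generator of the subsheaf $\det\sF\subseteq\wedge^\mu\sV_y$.

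Choose $x\in X_y$ with $\psi(x)>0$, and points $x_i\in X_{y_i}$ tending to $x$. Let $v_i\in\wedge^\mu\sV_{x_i}$ have $h_{Q_i}$-norm $1$ and $h_0$-norm $\psi_i(x_i)$. The tensor product of $v_i^{\otimes j}$ with a unit vector of $L_{x_i}$ extends to a section $\sigma_i$ of $\sV^{[\mu]}_{y_i}$ whose $h_{Q_i}$-norm is everywhere at most $A$.

These sections are bounded for $h_0$. So a subsequence converges to a section $\sigma$ of $\sV^{[\mu]}_y$, and $|\sigma(x)|_{h_0}=\psi(x)^j>0$. At each point of $X_y$, the vector $\sigma/A$ lies in the limit of the $h_{Q_i}$-unit balls. Up to the twist by a power of $L$, this limit is the image of a unit ball under $(\wedge^\mu(\ev\circ Q))^{\otimes j}$. Therefore $\sigma$ lies generically in the line $(\det\sF)^{\otimes j}\otimes L$, and $|\sigma|_{h_0}\le A\psi^j$. This means that
\[
0\ne\sigma\in H^0\big(X_y,(\det\sF)^{\otimes j}\otimes L\big).
\]
Since $j>\deg L|_{X_y}$, we get $\deg\sF\ge0$. As $\sV_y$ is stable of degree $0$, it follows that $\sF=\sV_y$.
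\end{proof}

\begin{prop}\label{PropMetric}
For each $y\in U$, the flat metric $h$ on $\sV_y$ can be scaled so that
\[
e^{-C\tau(y)}h_0\le h\le e^{C\tau(y)}h_0 .
\]
\end{prop}

\begin{proof}
The unit ball of the $L^2$ norm defined by $h$ on $H^0(X_y,\sV\otimes L)=\BC^D$ is the image of the standard unit ball under a positive definite matrix $Q$. Scale $h$ so that $\|Q\|=1$. By the two assertions of Lemma~\ref{LemmaGeneration}, the metrics $h$ and $h_Q$ agree up to a factor $e^{C\tau(y)}$. The same lemma, applied to the flat bundles $(\wedge^\mu\sV_y)^{\otimes j}$, then shows that $(y,e^{C\tau(y)},Q)\in\mathcal S$. Now apply Lemma~\ref{LemmaSemiAlg}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{ThmModerate}}
Let $\nabla_0$ be the Chern connection of $h_0$ on $X$, with curvature $F_0$. Write the Chern connection of $h$ as $\nabla_0+\theta$, so that $F=F_0+\bar\partial\theta$. The restriction of $\theta$ to $X_y$ does not depend on the scaling of $h$.

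On a standard disc, a flat unitary frame of $\sV_y$ is given by a holomorphic matrix $G$. By Proposition~\ref{PropMetric}, we may assume that $G$ and $G^{-1}$ are bounded by $e^{C\tau(y)}$. The flat connection is $d-dG\cdot G^{-1}$. So Cauchy's estimate at the center of the disc shows that $\theta|_{X_y}$ is bounded by $e^{C\tau(y)}$.

Let $v\in T_yU$ be a unit vector for $\omega_0$. Let $\tilde v$ be its lift orthogonal to the fiber, for the metric induced from $\BP^r\times U$. Then $\bar\partial\tilde v$ is a $(0,1)$-form on $X_y$ with values in $T_{X_y}$. Both $\bar\partial\tilde v$ and $\iota_{\tilde v}F_0$ are bounded by $e^{C\tau(y)}$, by (SA). On $X_y$ we have
\[
\alpha_v=\iota_{\tilde v}F_0+\theta(\bar\partial\tilde v)-\bar\partial(\theta(\tilde v)).
\]
The harmonic form $\alpha_v$ has the smallest $L^2$ norm for $h$ in its Dolbeault class. Using Proposition~\ref{PropMetric} once more, we get
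\[
\|\alpha_v\|_{L^2}\le\|\iota_{\tilde v}F_0+\theta(\bar\partial\tilde v)\|_{L^2}\le e^{C\tau(y)} .
\]
By Lemma~\ref{LemmaForm}, this is (M2). \qed

\section{Zariski closedness of the Betti strata}\label{SectionClosed}

\subsection{Proof of Theorem~\ref{ThmClosed}}
We may assume $t\ge1$. Let $Y$ be an irreducible component of the Zariski closure of $\SB(t)$, and let $d=\dim Y$. We must show that $Y\subseteq\SB(t)$.

Let $U\subseteq Y$ be a non-empty smooth affine Zariski open subset which misses the other components. The set $K=U\cap\SB(t)$ is Zariski dense in $U$, and it is closed in $U$ by Lemma~\ref{LemmaClosed}.

For $s\in K$, the Betti fiber through $s$ has a local irreducible component $Z_s$ of dimension at least $t$. All points of $Z_s$ lie in $\SB(t)$. So $Z_s\subseteq K$ near $s$, and in particular $d\ge t$. By Theorem~\ref{ThmModerate}, we may assume that the Betti form $\omega$ of $\nu|_U$ is moderate.

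We claim that $\omega$ has rank at most $d-t$ everywhere on $U$. Suppose instead that $\dim\ker\omega\le t-1$ at some point. Choose a linear map $\ell\colon\BC^m\to\BC^{t-1}$ which is injective on this kernel. Then
\[
\omega'=\omega+dd^c\log(1+|\ell|^2)
\]
is moderate, and it is positive at that point. For each $s\in K$, the set $Z_s\cap\ell^{-1}(\ell(s))$ has positive dimension at $s$. So it contains a non-constant disc centered at $s$. The maps $b$ and $\ell$ are constant on this disc, so $\omega'$ vanishes on it by Lemma~\ref{LemmaForm}. This contradicts Theorem~\ref{ThmMax} and proves the claim.

The rank of $\mathrm db$ is locally constant on a dense open subset of $U$. By the claim and the constant rank theorem, this subset lies in $\SB(t)$. It is dense in $Y$, and $\SB(t)$ is closed. Hence $Y\subseteq\SB(t)$. \qed

\begin{cor}\label{CorRank}
If $S$ is smooth and irreducible, then $\mathrm db$ has maximal rank on a dense open subset of $S$, and
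\[
r(\nu)=\dim S-\max\{t:\ \SB(t)=S\}.
\]
\end{cor}

\begin{proof}
Consider a non-empty open set on which $\ker \mathrm db$ has constant dimension $t$. It is contained in $\SB(t)$ and misses $\SB(t+1)$. By Theorem~\ref{ThmClosed}, $t$ is the largest integer with $\SB(t)=S$. The union of these open sets is dense.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmHeight}}
Let $\omega_\phi$ be the Betti form of the family pulled back to $T^\circ$. By \eqref{EqMass}, it suffices to prove that $\int\omega_\phi\ge\epsilon\deg\phi^*H$. This is trivial for constant $\phi$.

We argue by Noetherian induction. Let $Y\subseteq S$ be an irreducible closed subvariety of dimension $d\ge1$ which is not contained in $\SB(1)$. It is enough to find a dense Zariski open subset of $Y$, and a constant $\epsilon>0$ which works for all $\phi\colon T^\circ\to Y$ whose image meets this subset.

Choose a non-empty smooth affine Zariski open subset $U\subseteq Y$ on which the Betti form $\omega=dd^c\Phi$ is moderate. We have $\omega^d\not\equiv0$, since otherwise $Y\subseteq\SB(1)$ as at the end of the previous proof. By Proposition~\ref{PropSection}, we may assume that $\log|p|^2+\tau\le l\Phi$ on $U$.

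Suppose that the image of $\phi$ meets $U\setminus\{p=0\}$, and shrink $T^\circ$ so that it maps into this set. Both sides of the inequality pull back to subharmonic functions on $T^\circ$ with at most logarithmic growth. For such a function $u$, the mass $\int_{T^\circ}dd^cu$ is the sum over the punctures of $\limsup u/\log|\zeta|^{-2}$, where $\zeta$ is a local parameter. Therefore
\[
l\int_{T^\circ}\omega_\phi\ \ge\ \int_{T^\circ}\phi^*\omega_0 .
\]
The right side is the degree of the induced map $T\to\BP^m$. The projective embedding defined by a multiple of $H$ is given on a dense Zariski open subset of $U$ by polynomials of a fixed degree. If the image of $\phi$ meets this subset, then $\deg\phi^*H\le C\int\phi^*\omega_0$. This completes the proof. \qed

\section{The Betti rank and Ax--Schanuel}\label{SectionRank}

\subsection{Two inequalities on curves}
Let $\Gamma$ be a smooth projective curve of genus $g$, with canonical bundle $K$. Clifford's theorem for vector bundles \cite[Thm.~2.1]{BGN} says that $h^0\le\frac12\deg+\rk$ for semistable bundles of slope in $[0,2g-2]$. Applying it to the Harder--Narasimhan quotients gives the following.

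\begin{lemma}\label{LemmaClifford}
Let $\sG$ be a subsheaf of a semistable bundle of degree $0$ on $\Gamma$. Then $h^0(\sG\otimes K)\le g\rk\sG$. If $\sG\otimes K$ is generically generated by its sections, then $h^0(\sG\otimes K)\le g\rk\sG+\frac12\deg\sG$.
\end{lemma}

The next lemma extends to vector-valued functions the classical bound $\dim VV'\ge\dim V+\dim V'-1$.

\begin{lemma}\label{LemmaProduct}
Let $c\ge1$. Let $V$ and $V'$ be finite-dimensional $\BC$-subspaces of $\BC(\Gamma)^c$, each of which spans it over $\BC(\Gamma)$. Then the functions $\sum_\mu v_\mu v'_\mu$, for $v\in V$ and $v'\in V'$, span a $\BC$-vector space of dimension at least
\[
\frac{\dim V+\dim V'}{c}-1 .
\]
\end{lemma}

\begin{proof}
Let $x\in\Gamma$ be a general point, and let $\zeta$ be a coordinate near $x$. Let $V_i(x)\subseteq V$ consist of the elements which vanish to order at least $i$ at $x$. Let $G_i\subseteq\BC^c$ be the space of their coefficients of order $i$. Then $G_0=\BC^c$ and $\sum_i\dim G_i=\dim V$.

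As $x$ varies near a general point, the spaces $V_i(x)$ form vector bundles. Let $v_x=a(x)(\zeta-x)^{i+1}+\cdots$ be a local section of the bundle $V_{i+1}$. Then $\partial v_x/\partial x$ lies in $V_i(x)$, and its coefficient of order $i$ is $-(i+1)a(x)$. Hence $G_{i+1}\subseteq G_i$. Define a decreasing filtration $G'_i$ from $V'$ in the same way.

Choose a basis $(e_\mu)$ of $\BC^c$ adapted to both filtrations $G_\bullet$ and $(G'_\bullet)^\perp$. The dual basis $(e'_\mu)$ is then adapted to $G'_\bullet$. Let $l_\mu\ge1$ be the number of $i$ with $e_\mu\in G_i$, and define $l'_\mu\ge1$ likewise. Pair elements of $V$ with leading coefficient $e_\mu$ against elements of $V'$ with leading coefficient $e'_\mu$. This yields functions of each exact order $0,1,\dots,l_\mu+l'_\mu-2$ at $x$. Since $\sum_\mu(l_\mu+l'_\mu)=\dim V+\dim V'$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmRank}}
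The map $b$ has constant rank near $s$. Let $\Lambda$ be a small ball about $s$ in the Betti fiber. By the constant rank theorem, the subspace
\[
I:=\mathrm db_t(T_tS)\subseteq H^1(\pi,\fg)
\]
does not depend on $t\in\Lambda$. Let $\sE$ be the flat unitary bundle on $X_\Lambda$ with fiber $\fg_\BC$. It carries the flat non-degenerate trace form $(\ ,\ )$. Since the $\rho_i$ are irreducible, $\fg$ has no invariants. Hence
\begin{equation}\label{EqFlatH0}
h^0(X_t,\sG\otimes K)=(g-1)\rk\sG\quad\text{for every flat subbundle }\sG\subseteq\sE_t .
\end{equation}
Let $\Theta_t\subseteq H^0(X_t,K^2)$ be the annihilator of $\KS_t(T_t\Lambda)$ under Serre duality. By \eqref{EqModuli} and semi-continuity, we may assume that
\begin{equation}\label{EqTheta}
\dim\Theta_t\le g-3-3N^2\qquad\text{for all }t\in\Lambda .
\end{equation}

\smallskip
\emph{Step 1: a splitting of the variation of Hodge structure.} The space $H^1(\pi,\fg)$ underlies a polarized real variation of Hodge structure of weight $1$ on $\Lambda$, with $F^1_t=H^0(X_t,\sE\otimes K)$. By Lemma~\ref{LemmaForm}, $I$ consists of the classes $\alpha_v-\alpha_v^*$ with $v\in T_tS$, and $\alpha_v$ is complex linear in $v$. So $I$ is a sub-variation, and so is its orthogonal complement $I'$. We obtain holomorphic subbundles $W$ and $W'$ of $F^1$ with
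\[
H^0(X_t,\sE\otimes K)=W_t\oplus W'_t,\qquad I_\BC=W_t\oplus\overline{W_t} .
\]
This decomposition of $H^0$ is orthogonal for the $L^2$ metric.

Let $w$ and $w'$ be local sections of $W$ and $W'$, and let $v\in T_t\Lambda$. The Gauss--Manin derivative $\nabla_vw$ lies in $I_\BC$, so its cup product with $w'$ is zero. By Griffiths' formula for the derivative of the period map, this cup product is a non-zero constant times $\langle\KS_t(v),(w,w')\rangle$. Therefore
\begin{equation}\label{EqProducts}
(w,w')\in\Theta_t\qquad\text{for all }w\in W_t,\ w'\in W'_t .
\end{equation}

Let $\sA\subseteq\sE$ be the saturated subsheaf on $X_\Lambda$ such that $W$ generically generates $\sA\otimes K$. Define $\sA'$ from $W'$ in the same way. Replace $\Lambda$ by a ball about a general point. Then $\sA$ and $\sA'$ are subbundles, and they are generically generated in this sense on every fiber. Let $a$ and $a'$ be their ranks. We now work on one fiber $X_t$ and drop the index $t$.

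\smallskip
\emph{Step 2: $\sA$ and $\sA'$ are orthogonal.} Let $c$ be the generic rank of the trace pairing between $\sA$ and $\sA'$, and suppose that $c\ge1$. The left and right kernels $\sA_0\subseteq\sA$ and $\sA'_0\subseteq\sA'$ have ranks $a-c$ and $a'-c$. Since $\sA_0\subseteq\sA'^\perp$, we have $a-c\le N-a'$. So these two ranks add up to at most $N-c$.

Let $V$ and $V'$ be the images of $W$ and $W'$ in the spaces of sections of $(\sA/\sA_0)\otimes K$ and $(\sA'/\sA'_0)\otimes K$. By Lemma~\ref{LemmaClifford} and \eqref{EqFlatH0},
\[
\dim V+\dim V'\ \ge\ N(g-1)-(N-c)g\ =\ cg-N .
\]
The two quotient bundles are generically dual. So Lemma~\ref{LemmaProduct} and \eqref{EqProducts} give $\dim\Theta\ge g-N-1$, against \eqref{EqTheta}. Thus $c=0$, and
\begin{equation}\label{EqInclusions}
W\subseteq H^0(\sA\otimes K),\qquad W'\subseteq H^0(\sA^\perp\otimes K).
\end{equation}
Lemma~\ref{LemmaClifford} now gives $N(g-1)\le ag+\frac12\deg\sA+(N-a)g$, that is,
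\begin{equation}\label{EqDegree}
\deg\sA\ge-2N .
\end{equation}

\smallskip
\emph{Step 3: $\sA$ is flat.} We follow the method of \cite{LL}. Suppose that the second fundamental form
\[
\beta\in H^0(X_t,\Hom(\sA,\sE/\sA)\otimes K)
\]
is non-zero. Both $\sA$ and the flat connection exist on $X_\Lambda$. So $\beta$ lifts to a section with values in $\Omega^1_{X_\Lambda}|_{X_t}$. This bundle is the extension of $K$ by $T^*_t\Lambda\otimes\sO$ given by the Kodaira--Spencer class. Hence $\KS_t(v)\cup\beta=0$ for all $v\in T_t\Lambda$.

Put $\sG=\Hom(\sE/\sA,\sA)$, a subbundle of $\End\sE$. By Serre duality, the non-zero map $\sG\otimes K\to K^2$ given by pairing with $\beta$ sends global sections into $\Theta$. The bundle $\sG$ has rank $e=a(N-a)\le N^2$. Its degree is $N\deg\sA$, which is at least $-2N^2$ by \eqref{EqDegree}. Riemann--Roch, together with Lemma~\ref{LemmaClifford} applied to the kernel of this map, gives
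\[
e(g-1)-2N^2\ \le\ h^0(\sG\otimes K)\ \le\ (e-1)g+\dim\Theta .
\]
So $\dim\Theta\ge g-3N^2$, against \eqref{EqTheta}. Hence $\beta=0$.

\smallskip
\emph{Step 4: conclusion.} The subbundles $\sA$ and $\sA^\perp$ of $\sE_t$ are flat. By \eqref{EqFlatH0}, both inclusions in \eqref{EqInclusions} are equalities.

Let $\bar\sA$ be the flat subbundle conjugate to $\sA$ for the real structure $\fg$. The Hermitian complement of $\sA$ is $\bar\sA^\perp$. So $W'$, being the $L^2$-complement of $W$, also equals $H^0(\bar\sA^\perp\otimes K)$. Applying \eqref{EqFlatH0} to $\sA^\perp\cap\bar\sA^\perp$ gives $\sA=\bar\sA$. Thus $\sA$ comes from a real subrepresentation $\fa\subseteq\fg$, and
\[
I_\BC=W\oplus\overline W=H^1(\pi,\fa)_\BC .
\]
Finally $r(\nu)=\dim W=(g-1)\dim\fa$. \qed

\begin{rmk}\label{RmkSharp}
Let $g\ge3$. Consider tuples of $2g+2$ involutions of determinant $-1$ in $\mathrm U(2)$ with product $1$. Up to conjugation they form a space of real dimension $4g-2$. A general tuple restricts to an irreducible $\mathrm{SU}(2)$-representation of the fundamental group of a hyperelliptic curve.

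As the curve varies, the corresponding bundles fill out an open subset of a component of the fixed locus of the hyperelliptic involution in the relative moduli space. A cover of this component carries a non-abelian normal function. Its Betti fibers have $2g-1$ moduli. Its Betti rank is also $2g-1$, which is not a multiple of $g-1$.
\end{rmk}

\subsection{Proof of Theorem~\ref{ThmAS}}
Put $m=2g+3N^2$, and assume that no $\sV_i$ is isomonodromic over $S$. Condition (i) says that the bundles $\End_0\sV_{i,s}$ of traceless endomorphisms are stable and pairwise non-isomorphic for $s\in Z$. This is a Zariski open condition on $s$. So we may shrink $S$ and assume that it holds everywhere. We may also assume that the Kodaira--Spencer map of the pair $(X,\nu)$, which is algebraic, has a kernel of constant dimension $e$.

Replace $Z$ by a small open piece lying in the new $S$, on which the map to Teichm\"uller space has constant rank at least $m$. This piece is still Zariski dense, by the identity principle.

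The local classifying map $S\to P$ of \S\ref{SectionBetti} has constant rank and $e$-dimensional fibers, and $b$ factors through it. The image of $Z$ in $P$ has dimension at least $m$. Hence $Z\subseteq\SB(m+e)$. Clearly also $Z\subseteq\SB(\dim Z)$. As $Z$ is Zariski dense, Theorem~\ref{ThmClosed} shows that both strata equal $S$.

By Corollary~\ref{CorRank}, there is a point $s$ at which the Betti maps of $\nu$ and of all the $\sV_i$ have maximal rank. At this point
\[
\dim\ker \mathrm db_s=\dim S-r(\nu)\ \ge\ \max\{m+e,\ \dim Z\}.
\]
By \eqref{EqDiffeo}, the intersection $\ker \mathrm db_s\cap\ker\KS_s$ has dimension $e$. So \eqref{EqModuli} holds at $s$. By Theorem~\ref{ThmRank}, the image of $\mathrm db_s$ is $H^1(X_s,\fa)$ for a subrepresentation $\fa\subseteq\fg$.

Since (i) holds at $s$, the subrepresentation $\fa$ is the sum of some of the factors $\mathfrak{su}(n_i)$. It cannot omit the $i$-th factor, because the Betti map of $\sV_i$ has non-zero derivative at $s$. Hence $\fa=\fg$ and $r(\nu)=N(g-1)$. The displayed inequality now gives $\dim S\ge\dim Z+N(g-1)$. \qed

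\section{Questions towards the arithmetic situation}\label{SectionFuture}

Assume that $X\to S$ and $\nu$ are defined over a number field $E$. For $s\in S(\overline{\BQ})$, let $\hat h_\nu(s)$ be the infimum of the normalized arithmetic degrees of $-\widehat{\ch}_2$, over all Hermitian models of $\sV_s$ on regular arithmetic surfaces over number fields. This is a canonical height of the kind proposed in \cite{Zh}. The first question is the analogue of \cite[Conj.~7.1]{GZ2} and of the main theorem of \cite{GZ1}.

\begin{ques}
Is $\SB(t)$ defined over $E$? Are there constants $\epsilon>0$ and $c$ such that $\hat h_\nu(s)\ge\epsilon h_H(s)-c$ for all algebraic points $s$ outside $\SB(1)$?
\end{ques}

Theorem~\ref{ThmHeight} proves this inequality over complex function fields. Over number fields one would also have to control the function $p$ of Proposition~\ref{PropSection} at the finite places, and we have not done so.

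Below $2g$ moduli, Remark~\ref{RmkSharp} shows that bundles pulled back from orbifold curves must be counted as special.

\begin{ques}
Does Theorem~\ref{ThmAS} remain true without condition \textup{(ii)}, if $N(g-1)$ is replaced by the relative dimension of the smallest subvariety of the relative moduli space over $S$ which contains the image of $\nu$ and is a union of isomonodromic leaves?
\end{ques}

\end{document}
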